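# Quantum Brownian Motion in Heat Baths with Long Memory

Claude

*Autonomous unpublished manuscript*

**Abstract:** A quantum particle hops on $\mathbb Z^d$ and interacts at each site with a separate thermal Bose field. De Roeck, Fröhlich and Pizzo proved that it diffuses if the coupling is weak and the reservoir correlations decay exponentially. We prove the central limit theorem, with a positive-definite diffusion matrix, at every non-zero coupling and without any rate of decay. The spectral density may be an analytic density multiplied by an arbitrary measurable function that is bounded above and below. For $d\ge2$, this factor may also be an unbounded Muckenhoupt weight. This covers the sub-Ohmic baths, whose correlations decay like $t^{-a}$ with arbitrarily small $a>0$.

**KEY WORDS:** quantum diffusion, long memory, sub-Ohmic reservoirs, Muckenhoupt weights

## 1 Introduction

### 1.1 Diffusion and memory

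Brownian motion is usually explained by loss of memory: the displacement of the particle is a sum of almost independent increments. In a Hamiltonian model, the history of the particle is recorded in the heat bath, and the record fades only as fast as the bath correlations decay.

For many standard baths this decay is not integrable in time. A sub-Ohmic spectral density gives correlations of order $t^{-a}$ with $0<a<1$, and a single jump in the form factor gives $t^{-1}$. We show that diffusion survives memory of this kind.

### 1.2 Informal description of the model and main results

We study the model of [8]. Its formal Hamiltonian is
$$H_\lambda=\varepsilon(P)+\sum_{x\in\mathbb Z^d}d\Gamma(\omega_x)+\lambda\sum_{x\in\mathbb Z^d}1_x\otimes\big(a_x(\phi)+a_x^*(\phi)\big),$$
where $1_x=|x\rangle\langle x|$. The reservoirs start in equilibrium at inverse temperature $\beta$. Their effect on the particle is determined by the Fourier transform $\psi$ of their correlation function.

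In [8], $\psi$ is analytic in a strip and $\lambda$ is small. We allow every $\lambda\ne0$ and take $\psi=w|\varphi|^2$, where $\varphi$ is analytic and $w$ is subject only to conditions on its size. We prove that the position at time $t$, divided by $\sqrt t$, converges to a non-degenerate Gaussian.

Two mechanisms replace the decay of correlations. Memory carried by many bosons is damped exponentially in their number, because the past and future of the weight $w$ lie at a positive angle. Memory carried by few bosons is diluted in space, because the particle spreads over many reservoirs.

### 1.3 Related results

The closest earlier result is [8]. It was extended to a weakly driven particle, again at weak coupling, in [9]. For a heavy particle with spin, weakly coupled to a single field, diffusion was proved in [7, 11]. The weakest decay assumption there is integrability of the correlations against $t^\alpha$ for some $\alpha>1/4$.

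For finite systems, return to equilibrium is known at weak coupling for integrable correlations [10]. For the spin-boson model with small tunnelling and a regular form factor, it is known at arbitrary coupling [17]. Diffusion at arbitrary strength of a Markovian random potential was proved in [15].

We borrow several ideas. The positive-temperature representation comes from [1, 14], and our equilibrium vector is the perturbed KMS vector of [6], written as a path integral. The angle between past and future comes from prediction theory [12, 13]. The time-integrated bounds are a form of Kato smoothness [16], and the Wick expansion in Section 6 is of the kind used in [2]. The resolvent argument in Section 4 is in the spirit of [18]. The separation into few and many bosons is suggested by the theory of noise sensitivity [3].

### 1.4 Outline

Sections 2 and 3 contain the model and the results. Section 4 reduces the results to three technical theorems, which are proved in Sections 5, 6 and 7. Examples are given in Appendix A.

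## 2 Model

### 2.1 Conventions and notation

The constants $c,C>0$ depend only on the model, including $\lambda$ and $\beta$, and may change from line to line. On a bosonic Fock space, $\mathrm{vac}$ is the vacuum and $N$ is the number operator. We set
$$\chi_\nu=1(N\le\nu),\qquad \Phi(F)=a(F)+a^*(F),\qquad \mathcal W(F)=e^{a^*(F)-a(F)}.$$
The standard basis of $\ell^2(\mathbb Z^d)$ is $(e_x)$, and $\mathbb T^d=[-\pi,\pi]^d$.

### 2.2 The particle

**Assumption 2.1.** The function $\varepsilon$ on $\mathbb T^d$ is real-analytic, real and even. The points $z$ at which its Fourier coefficient $\varepsilon_z$ is non-zero generate $\mathbb Z^d$.

We subtract a constant so that $\varepsilon_0=0$. The assumption in [8] allows these points to generate a sublattice of finite index. The dynamics then preserves each coset, so our diffusion theorem extends to that case by a linear change of coordinates.

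### 2.3 The reservoirs

Fix $0<\beta<\infty$ and put $T_\beta=(e^{\beta\omega}-1)^{-1}$. The reservoir correlation function is
$$\hat\psi(t)=\langle\phi,T_\beta e^{it\omega}\phi\rangle+\langle\phi,(1+T_\beta)e^{-it\omega}\phi\rangle=\int e^{i\xi t}\psi(\xi)\,d\xi .$$
It obeys the KMS relation
$$\psi(-\xi)=e^{\beta\xi}\psi(\xi).\tag{2.1}$$

**Assumption 2.2.** We have $\psi=w|\varphi|^2$, where:

1. $\varphi\not\equiv0$, and both $\varphi$ and $e^{\beta\xi/2}\varphi$ belong to the Hardy space $H^2$ of a strip around $\mathbb R$.
2. $w$ is measurable, $\inf w>0$, $\sup_a\int_a^{a+1}w<\infty$, and
$$\sup_{I\text{ interval}}\ |I|^{-2}\int_Iw\int_Iw^{-1}<\infty.\tag{$A_2$}$$
3. If $d=1$, then $w$ is bounded.

Conditions 2 and 3 hold whenever $c\le w\le C$. Rescaling $\varphi$, we assume that $w\ge2$.

We use two classical consequences of $(A_2)$. The Hilbert transform is bounded on $L^2(w\,d\xi)$ [13]. Also, for some $q>1$, the reverse Hölder inequality $(|I|^{-1}\int_Iw^q)^{1/q}\le C|I|^{-1}\int_Iw$ holds on all intervals [4]. Hence there is $\delta\in(0,1]$ such that
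$$\int_Iw\le C|I|^\delta,\qquad\int_I(w-\Lambda)_+\le C\Lambda^{-\delta}\qquad(|I|\le1,\ \Lambda\ge1).\tag{2.2}$$
If $w$ is bounded, we take $\delta=1$.

### 2.4 The dynamics

Let $\mathfrak h\subset L^2(\mathbb R,d\tau)$ be the Hilbert space with norm
$$\|v\|_{\mathfrak h}^2=\int w|\check v|^2d\xi,\qquad \check v(\xi)=(2\pi)^{-1/2}\int e^{i\xi\tau}v(\tau)\,d\tau .$$
With $s=-i\partial_\tau$, we have $e^{-its}v=v(\cdot-t)$, so we call $\tau$ the *age* of a boson. For $0\le\sigma\le\beta/2$, define $g^\sigma$ by $\check g^\sigma=\lambda e^{\sigma\xi}\varphi$. Put $g^l=g^0$ and $g^r=g^{\beta/2}$. We have
$$\|1_Iv\|_{\mathfrak h}\le C\|v\|_{\mathfrak h}\quad\text{for every interval or half-line }I,\tag{2.3}$$
$$\|v\|_{\mathfrak h}^2\le CT^{1-\delta}\|v\|_2^2\quad\text{if $v$ is supported in an interval of length }T\ge1,\tag{2.4}$$
$$\|1_{|\tau|>a}\,g^\sigma\|_{\mathfrak h}\le Ce^{-ca}.\tag{2.5}$$
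The first bound is the boundedness of the Hilbert transform. The second follows from (2.2) and the Plancherel–Pólya inequality $\sum_I\sup_I|\check v|^2\le CT\|v\|_2^2$, summed over a partition into intervals of length $1/T$. Both hold for Hilbert-space-valued functions. The third follows from the Paley–Wiener theorem and (2.4) on unit intervals.

Let $\mathscr F$ be the Fock space over $\ell^2(\mathbb Z^d)\otimes\mathfrak h$, and let $\mathscr H=\ell^2(\mathbb Z^d\times\mathbb Z^d;\mathscr F)$. We call the two lattice coordinates the left and right particle, and label them by $\#\in\{l,r\}$. The Liouvillean is
$$L=\varepsilon(P^l)-\varepsilon(P^r)+d\Gamma(s)+\sum_x\big(1_x^l\Phi(e_x\otimes g^l)-1_x^r\Phi(e_x\otimes g^r)\big).$$
It is essentially self-adjoint on vectors with finitely many bosons of bounded frequency [5]. We write $U_t=e^{-itL}$ and $A(u)=U_uAU_{-u}$.

By (2.1), $\langle g^l,e^{-its}g^r\rangle$ is real. Thus left and right fields commute, and so do observables of the left and right particle at arbitrary times. Since $\langle g^l,e^{-its}g^l\rangle=\lambda^2\hat\psi(t)$, the reduced dynamics of [8] is given by
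$$\operatorname{Tr}[S\,\mathcal Z_t^\lambda(\rho)]=\langle\Psi,U_{-t}S^lU_t\Psi\rangle,\qquad\Psi=\rho^{1/2}\otimes\mathrm{vac}.\tag{2.6}$$

Finally, $f(\xi)\varphi(\xi)\mapsto e^{\beta\xi/2}\overline{f(-\xi)}\varphi(\xi)$ defines an antiunitary involution of $\mathfrak h$. Its second quantization, combined with the exchange of the two particles, is denoted by $J$. It satisfies $JU_tJ=U_t$ and $J1_x^lJ=1_x^r$.

## 3 Result

Suppose that Assumptions 2.1 and 2.2 hold. Let $\lambda\neq0$ be arbitrary, and let $\rho$ be any density matrix on $\ell^2(\mathbb Z^d)$.

**Theorem 3.1 [Equipartition].** *There is a probability density $\pi_\lambda$ on $\mathbb T^d$, independent of $\rho$, such that*
$$\lim_{t\to\infty}\operatorname{Tr}[f(P)\mathcal Z_t^\lambda(\rho)]=\int f\pi_\lambda,\qquad f\in L^\infty(\mathbb T^d).$$
*As $\lambda\to0$, we have $\pi_\lambda=e^{-\beta\varepsilon}/\int e^{-\beta\varepsilon}+O(\lambda^2)$ in $L^1$.*

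Our main result concerns the position distribution $\mu_t^\lambda(x)=\operatorname{Tr}[1_x\mathcal Z_t^\lambda(\rho)]$.

**Theorem 3.2 [Diffusion].** *There is a real positive-definite matrix $D_\lambda$, independent of $\rho$, such that*
$$\lim_{t\to\infty}\sum_x\mu_t^\lambda(x)\,e^{i(q,x)/\sqrt t}=e^{-\frac12(q,D_\lambda q)},\qquad q\in\mathbb R^d.$$

**Remark 3.3.** In every dimension, the assumptions allow $\hat\psi$ to violate any prescribed rate of decay. For $d\ge2$, they allow $\hat\psi(t)\sim c|t|^{-a}$ for every $a\in(0,1)$. See Appendix A.

**Remark 3.4.** One would like to prove Theorem 3.2 for every non-zero integrable $\psi$ satisfying (2.1). We do not achieve this. In particular, sub-Ohmic baths in $d=1$ and densities that vanish on an interval are not covered. We also make no claim about the convergence of moments or the small-$\lambda$ expansion of $D_\lambda$, which [8] obtains under its stronger hypotheses.

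## 4 Discussion and outline of the proof

### 4.1 Translation invariance

Let $\mathcal T_y$ translate both particles and all bosons by $y$. Our fiber space is $\mathscr K=1_0^r\mathscr H$. For $\zeta\in\mathscr K$ and $k\in\mathbb T^d$, put
$$I_k\zeta=\sum_ye^{i(k,y)}\mathcal T_y\zeta .$$
This vector is not normalizable, but $\|1_x^\#I_k\zeta\|=\|\zeta\|$. We have $U_tI_k=I_ke^{-itL_k}$, where $L_k$ is self-adjoint on $\mathscr K$ and
$$B_k:=L_k-L_0=-\sum_y\varepsilon_y(e^{i(k,y)}-1)\mathcal T_y'.\tag{4.1}$$
Here $\mathcal T_y'$ translates only the left particle and the bosons. The transform $\hat\Psi(k)=\sum_ye^{-i(k,y)}\mathcal T_{-y}1_y^r\Psi$ identifies $L$ with the direct integral of the operators $L_k$.

### 4.2 Return to equilibrium in the zero fiber

Let $\mu$ be the signed measure on piecewise constant paths $\gamma:[0,\beta/2]\to\mathbb Z^d$ that gives weight $-\varepsilon_z\,d\sigma$ to a jump by $z$ at time $\sigma$. Put
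$$F_\gamma=-\int_0^{\beta/2}e_{\gamma_\sigma}\otimes g^\sigma d\sigma,\qquad S_\gamma=\iint_{\sigma<\sigma'}1(\gamma_\sigma=\gamma_{\sigma'})\langle g^0,g^{\sigma'-\sigma}\rangle\,d\sigma\,d\sigma',$$
$$\Omega=\mathcal N\int_{\gamma_{\beta/2}=0}d\mu(\gamma)\,e^{S_\gamma}\,|\gamma_0,0\rangle\otimes e^{a^*(F_\gamma)}\mathrm{vac},\tag{4.2}$$
where $\mathcal N>0$ will be chosen so that $\|\Omega\|=1$. We write $\Omega_y=\mathcal T_y\Omega$ and $\Omega^\infty=I_0\Omega$.

Fix a sufficiently small $c_0>0$. We call $j\in\mathscr K$ *localized with constant $K$* if for each $R\ge2$ there is a vector $j_R$ with the following properties. Its left particle and bosons lie within distance $R$ of the origin, its ages lie in $[1-R,R-1]$, and
$$\|e^{2N}j_R\|\le K,\qquad\|e^{2N}(j-j_R)\|\le Ke^{-c_0R}.$$

**Lemma 4.1.** *The integral in (4.2) is non-zero, and $L_0\Omega=0$. The vectors $\Omega$ and $B_k\Omega/|k|$ are localized, uniformly in $k\neq0$.*

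*Proof.* Both $S_\gamma$ and $\|F_\gamma\|$ are bounded, and the length of the path has an exponential moment under $|\mu|$. Localization follows from this, (2.5) and (4.1).

Only the constant path has $F_\gamma$ supported at the origin. The image of $e^S\mu$, restricted to closed paths, under $\gamma\mapsto F_\gamma$ therefore has an atom. Its Laplace transform does not vanish identically, so the integral is non-zero.

Pair $\Omega^\infty(x,y)$ with $e^{a^*(h)}\mathrm{vac}$, where $h$ has bounded frequency. This gives a path integral with integrand $\exp(S_\gamma+\langle h,F_\gamma\rangle)$. Shift its time interval to $[a,a+\beta/2]$. This replaces $h$ by $e^{-as}h$, so the derivative at $a=0$ is the action of $-d\Gamma(s)$.

The same derivative can be computed by moving the endpoints. The left endpoint contributes $\varepsilon(P^l)+\Phi(e_x\otimes g^l)$. The right endpoint contributes $-\varepsilon(P^r)-\Phi(e_y\otimes g^r)$, because (2.1) gives $\langle g^r,g^\sigma\rangle=\langle g^0,g^{\beta/2-\sigma}\rangle$. Equating the two expressions proves $L_0\Omega=0$. ∎

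**Theorem 4.2.** *As $|t|\to\infty$, $e^{-itL_0}$ converges weakly to $|\Omega\rangle\langle\Omega|$. Moreover, for each $\Psi$ in a dense subset of $\mathscr H$ there is a continuous map $k\mapsto\Psi_k\in\mathscr K$ such that*
$$\langle\Psi,U_{-t}SU_t\Psi\rangle=\langle\Psi_k,e^{itL_k}S\Omega\rangle\tag{4.3}$$
*whenever $S=f(P^l)e^{i(k,X^l)}$ with $f$ bounded. In particular, $\langle\Psi_0,\Omega\rangle=\|\Psi\|^2$.*

### 4.3 Spreading and loss of memory

The next theorem says that the particle spreads at least diffusively, up to logarithms.

**Theorem 4.3.** *There are $c,C>0$ such that, if $T\ge C$ and $|k|^2T\ge(\log T)^C$, then*
$$\frac1T\int_0^T\|e^{-itL_k}\Omega-\Omega\|^2dt\ge c.$$

The central estimate says that the forward and backward evolutions are almost orthogonal.

**Theorem 4.4.** *Let $j,j'$ be localized with constant $K$. For $T\ge C$ and $k\in\mathbb T^d$, put*
$$\theta=(T^{-1}+iL_k)^{-1}j,\qquad\theta'=(T^{-1}-iL_k)^{-1}j'.$$
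*If $\theta'\perp\Omega$, then*
$$|\langle\theta',\theta\rangle|\le Ce^{-c\sqrt{\log T}}\big(\|\theta\|^2+\|\theta'\|^2+K^2T\big).$$

*Proof of Theorem 3.1.* By (2.6), Theorem 4.2 and density, the limit is $\langle\Omega,f(P^l)\Omega\rangle$. This defines $\pi_\lambda$. The vacuum component of the integral in (4.2) is $e^{-\beta\varepsilon(P)/2}e_0+O(\lambda^2)$, and the remaining components have norm $O(\lambda)$. The expansion follows. ∎

*Proof of Theorem 3.2.* Let $Q=1-|\Omega\rangle\langle\Omega|$ and $j_k=QB_k\Omega/|k|$. For $z>0$, define
$$\theta=(z+iQL_kQ)^{-1}j_k,\qquad\theta'=(z-iQL_kQ)^{-1}j_k,\qquad\Sigma(z,k)=\langle j_k,\theta\rangle.$$
The Feshbach formula reads
$$\langle\Omega,(z+iL_k)^{-1}\Omega\rangle^{-1}=z+i\langle\Omega,B_k\Omega\rangle+|k|^2\Sigma(z,k).\tag{4.4}$$
The middle term vanishes at $k=0$, is smooth, and is even by inversion symmetry.

We have $\|\theta\|^2=\|\theta'\|^2=\operatorname{Re}\Sigma/z$ and $\partial_z\Sigma=-\langle\theta',\theta\rangle$. Also,
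$$(z+iL_k)\theta=j_k+i|k|\Sigma\,\Omega,\qquad(z-iL_k)\theta'=j_k-i|k|\overline\Sigma\,\Omega.$$
Theorem 4.4 therefore gives, for $z$ below a fixed $z_0$,
$$|\partial_z\Sigma|\le Cz^{-1}e^{-c\sqrt{|\log z|}}\big(1+|\Sigma|+|k|^2|\Sigma|^2\big).$$
The prefactor is integrable at zero, and $|\Sigma(z_0,k)|\le C$. Gronwall's inequality bounds $\Sigma$ by a constant as long as $|k|^2|\Sigma|\le1$. For small $k$, it thus bounds $\Sigma$ on all of $(0,z_0]$. Consequently,
$$|\Sigma(z,k)-\Sigma(z_1,k)|\le Ce^{-c\sqrt{|\log z_1|}},\qquad0<z\le z_1\le z_0.\tag{4.5}$$

By the resolvent identity, $|k|^2\Sigma(z_1,k)$ equals a quadratic form in $k$ up to $O(|k|^3z_1^{-2})$. These quadratic forms converge as $z_1\to0$, at the rate (4.5). Choosing $z_1=|k|^{1/4}$ in (4.4) and (4.5), we obtain a complex symmetric matrix $D_\lambda$ with $\operatorname{Re}D_\lambda\ge0$ such that, for $0<z\le|k|^{1/4}$,
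$$\langle\Omega,(z+iL_k)^{-1}\Omega\rangle^{-1}=z+\tfrac12(k,D_\lambda k)+O\big(|k|^2e^{-c_1\sqrt{|\log|k||}}\big),\tag{4.6}$$
with some $c_1>0$.

Put $k=q/\sqrt t$. By (4.6), the Stieltjes transform of the spectral measure of $tL_k$ in $\Omega$ converges to that of a possibly degenerate Cauchy law. The measures converge weakly, so
$$\langle\Omega,e^{-itL_k}\Omega\rangle\to e^{-\frac12(q,D_\lambda q)}.$$
For $\zeta$ in the domain of $L_0$,
$$\langle L_0\zeta,e^{itL_k}\Omega\rangle=\langle\zeta,e^{itL_k}B_k\Omega\rangle-\langle B_k\zeta,e^{itL_k}\Omega\rangle\to0.$$
The range of $L_0$ is dense in $\Omega^\perp$ by Theorem 4.2. Hence $e^{itL_k}\Omega$ converges weakly to $e^{-\frac12(q,\overline{D_\lambda}q)}\Omega$.

By (4.3) and density, the characteristic function in Theorem 3.2 converges to $e^{-\frac12(q,\overline{D_\lambda}q)}$. An even limit of characteristic functions is real, so $D_\lambda$ is real.

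Finally, suppose that $(q,D_\lambda q)=0$ for some $q\ne0$. Let $k\to0$ parallel to $q$, and set
$$z=T^{-1}=|k|^2e^{-\frac12c_1\sqrt{|\log|k||}}.$$
Then (4.6) gives $z\int_0^\infty e^{-zt}\|e^{-itL_k}\Omega-\Omega\|^2dt\to0$. This contradicts Theorem 4.3. ∎

## 5 Asymptotic fields and proof of Theorem 4.2

### 5.1 A priori estimates

Let $M_+(a)$ count the bosons in the orthogonal complement, in $\mathfrak h$, of the functions supported in $[a,\infty)$. Define $M_-(a)$ in the same way using $(-\infty,a]$, and put $M_\pm=M_\pm(0)$. For $t\ge0$, we have $M_\pm(\mp t)\le M_\pm\le N$.

**Lemma 5.1.**

1. *If $F$ is a real function of $(X^l,X^r)$ with sufficiently small Lipschitz constant, then $\|e^FU_te^{-F}\|\le e^{C|t|}$.*
2. *For $p\ge0$, $\|(N+1)^pU_t(N+1)^{-p}\|\le C_p(1+|t|)^{2p}$. Also, $\|e^NU_te^{-2N}\|\le e^{Ct^2}$.*
3. *For $t\ge0$, $\|e^{M_\pm}U_{\pm t}e^{-2M_\pm(\mp t)}\|\le C$.*
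4. *There is $\vartheta<1$ such that $\|\vartheta^{-N}e^{-M_-}e^{-M_+}\|\le1$.*

*Statements 2–4 also hold on every fiber.*

*Proof.* Conjugation by $e^F$ changes $L$ by a bounded operator, which proves 1. The first bound in 2 follows by differentiating moments of $N$, since commuting with a field lowers the degree in $N$ by $1/2$.

For 3 with the upper sign, use the interaction picture and put $M=M_+(-t)$. At time $u$, the component of the coupling counted by $M$ has norm at most $e(u)=Ce^{-c(t-u)}$, by (2.5). Let $E=\int_0^te(u)\,du$, and let $\gamma(u)$ decrease from 2 to 1 with derivative $-e(u)/E$. If $\zeta_u$ is the evolving vector multiplied by $e^{\gamma(u)M}$, then
$$\partial_u\|\zeta_u\|^2\le e(u)\big(-2E^{-1}\|M^{1/2}\zeta_u\|^2+C\|M^{1/2}\zeta_u\|\|\zeta_u\|\big)\le CEe(u)\|\zeta_u\|^2.$$
This gives the bound $e^{CE^2}\le C$. The lower sign is symmetric. Taking $M=N$ and $e(u)=C$ proves the second bound in 2.

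By (2.3), a unit vector of $\mathfrak h$ cannot be close both to the functions supported in $\mathbb R_+$ and to those supported in $\mathbb R_-$. Thus $e^{-M_-}e^{-M_+}$ has norm $\vartheta<1$ on the one-boson space. Second quantization gives 4. ∎

### 5.2 Asymptotic annihilation operators

Let $\alpha_x(\tau)$ evaluate one argument of an $n$-boson wave function at $(x,\tau)$ and multiply it by $\sqrt n$. We regard $\alpha_x\zeta$ as an element of $\mathfrak h\otimes\mathscr H$, so that $\|\alpha_0I_k\zeta\|=\|N^{1/2}\zeta\|$. Put
$$G_x(\tau;u)=g^l(\tau-u)1_x^l(u)-g^r(\tau-u)1_x^r(u).$$
Since $[\alpha_x(\tau),\Phi(e_y\otimes v)]=\delta_{xy}v(\tau)$, we have the pull-through formula
$$\alpha_x(\tau)U_t=U_t\alpha_x(\tau-t)-i\int_0^tG_x(\tau;u)\,du\;U_t.\tag{5.1}$$
Define
$$\alpha_x^\pm(\tau)=\alpha_x(\tau)+i\int_0^{\mp\infty}G_x(\tau;u)\,du,\qquad\Delta_x(\tau)=\alpha_x^+(\tau)-\alpha_x^-(\tau).$$
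The operators $\Delta_x(\tau)$ are uniformly bounded, and (5.1) gives
$$\alpha_x^\pm(\tau)U_t=U_t\alpha_x^\pm(\tau-t).\tag{5.2}$$
For a Schwartz function $f$, we write $\alpha_x^\pm(f)=\int f(\tau)\alpha_x^\pm(\tau)\,d\tau$, and similarly for $\Delta_x$.

Let $b(\tau)=\alpha_0^{\operatorname{sgn}\tau}(\tau)$. By (2.3) and (2.5),
$$b=\alpha_0+\sum_\#\int du\,v_u^\#\otimes1_0^\#(u),\qquad\|v_u^\#\|_{\mathfrak h}\le Ce^{-c|u|}.\tag{5.3}$$
We collect these operators in $Y=(b,\ e^{-|\tau|}\Delta_0(\tau))$, which takes values in $(\mathfrak h\oplus L^2(\mathbb R))\otimes\mathscr H$.

By (5.2) and stationarity, $\|\alpha_0^\pm(\tau)\Omega^\infty\|$ is independent of $\tau$. By (5.3), it is square integrable on a half-line. It therefore vanishes. Together with Lemma 5.1(1), this gives
$$\sum_yY\Omega_y=0,\qquad\|Y\Omega_y\|\le Ce^{-c|y|}.\tag{5.4}$$

### 5.3 A uniqueness lemma

Call $h$ *admissible* if its Fourier transform is smooth and has compact support avoiding the real zeros of $\varphi(\xi)\varphi(-\xi)$. These zeros form a discrete set.

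**Lemma 5.2.** *Let $F$ be measurable and polynomially bounded on $\{u'<u\}$. If $\iint_{u'<u}h(u)h'(u')F(u,u')=0$ for all admissible $h,h'$, then $F=0$.*

*Proof.* Extend $F$ by zero and use the variables $u$ and $u-u'$. Given $\xi$, choose $\xi'$ such that neither $\xi'$ nor $\xi-\xi'$ is one of the zeros. Smear $F$ in $u$ with a test function whose frequencies are sufficiently close to $\xi$. The result is supported on a half-line, and its Fourier transform vanishes on an interval. It is zero by Schwarz reflection. Since $\xi$ is arbitrary, $F=0$. ∎

Call a family $\zeta(x,y)\in\mathscr F$ *tempered* if $\|1_x^l\zeta\|$ and $\|1_x^r\zeta\|$ grow at most polynomially in $x$. Identities involving $\alpha^\pm(f)\zeta$ are tested against vectors with all moments of $N$, $X^l$ and $X^r$. By Lemma 5.1, the adjoints of our operators preserve these test vectors.

Let $\mathfrak A$ be the $*$-algebra, without unit, generated by the operators
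$$A=\iint_{u'<u}h(u)h'(u')\,[1_y^l(u'),1_x^l(u)]\,du\,du',\qquad h,h'\text{ admissible}.\tag{5.5}$$
For $A\in\mathfrak A$, the function $u\mapsto A(u)$ extends to an entire function with values in $\mathfrak A$. Put $\tilde A=JA(i\beta/2)^*J$. This operator commutes with all observables of the left particle.

**Lemma 5.3.** *A tempered vector annihilated by all $\alpha_x^\pm(f)$ is a multiple of $\Omega^\infty$. The vectors $\tilde A\Omega^\infty$, $A\in\mathfrak A$, are dense in $\mathscr H$.*

*Proof. Step 1: irreducibility.* Suppose that a bounded operator $Z$ commutes with $\mathfrak A$ and $J\mathfrak AJ$. By Lemma 5.2, it commutes with $[1_y^\#(u'),1_x^\#(u)]$. Differentiating at $u'=u$ shows that it commutes with $E_{xy}^\#(u)$, where
$$E_{xy}=\varepsilon_{x-y}\big(|x\rangle\langle y|+|y\rangle\langle x|\big).$$
By Assumption 2.1, these operators generate all particle observables. Hence $Z(t)$ acts only on $\mathscr F$, and the hopping terms do not contribute to its evolution.

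It follows that $Z(t)$ is generated by $d\Gamma(s)+\Phi(e_x\otimes g^l)-\Phi(e_y\otimes g^r)$ for every pair $x,y$. Comparing two pairs, we see that $Z$ commutes with
$$\exp\Big(i\Phi\Big((e_x-e_{x'})\otimes\int_a^{a'}e^{ius}g^\#du\Big)\Big).$$
The weak limit $x'\to\infty$ removes $e_{x'}$, up to a non-zero factor.

The real span of the translates of $g^l$ and $g^r$ is dense in $\mathfrak h$. Indeed, if $\check v=f\varphi$ is real-orthogonal to them, then
$$\overline{f(\xi)}+e^{\beta\xi}f(-\xi)=0=\overline{f(\xi)}+f(-\xi),$$
so $f=0$. Thus $Z$ commutes with all Weyl operators and is a scalar.

The same use of Lemma 5.2 shows that $\mathfrak A\zeta=0$ implies $\zeta=0$ for tempered $\zeta$.

*Step 2: an algebraic relation.* An admissible $h$ can be written as $h(u)=\int f(\tau)g^l(\tau-u)\,d\tau$ with $f$ Schwartz. Replacing $g^l$ by $g^r$ gives $h(u-i\beta/2)$. By (5.2),
$$[\alpha_y^+(\tau),1_x^\#(u)]=-i\int_{-\infty}^u[G_y(\tau;u'),1_x^\#(u)]\,du'.$$
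For $A$ as in (5.5), this yields
$$A-\tilde A=[\Delta_x(f),\alpha_y^+(f')].\tag{5.6}$$
Every vector considered in the lemma therefore satisfies $A\zeta=\tilde A\zeta$ for all generators, and hence for all $A\in\mathfrak A$. The space of tempered solutions of these relations is $J$-invariant and contains $\Omega^\infty$.

*Step 3: uniqueness.* Let $\zeta,\zeta'$ be non-zero solutions fixed by $J$. The vector $A\zeta'=\tilde A\zeta'$ decays rapidly in both particle coordinates, so the following pairings converge absolutely. The relations give
$$\langle\zeta,A\zeta'\rangle=\langle\zeta',A(i\beta/2)\zeta\rangle.$$
Thus $z\mapsto\langle\zeta,A(z)\zeta'\rangle$ is entire, $i\beta$-periodic and polynomially bounded. It is constant, and so $\langle\zeta,A\zeta'\rangle=\langle\zeta',A\zeta\rangle$.

The closure of $\{(A\zeta,A\zeta'):A\in\mathfrak A\}$ is invariant under $\mathfrak A$ and $J\mathfrak AJ$. By Step 1, it has the form $\mathscr H\otimes E$ with $E\subset\mathbb C^2$. It is orthogonal to every $(A\zeta',-A\zeta)$, so $E\ne\mathbb C^2$. A non-trivial combination of $\zeta$ and $\zeta'$ is therefore annihilated by $\mathfrak A$, and hence vanishes.

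Finally, the closure of $\{\tilde A\Omega^\infty\}=\mathfrak A\Omega^\infty$ is invariant and non-zero, so it equals $\mathscr H$. ∎

*Proof of Theorem 4.2.* If $N^{1/2}\zeta\in\mathscr K$, then (5.2) and (5.3) give
$$\|\alpha_x^\pm(f)U_{\mp t}I_0\zeta\|=\|\alpha_x^\pm(f(\cdot\mp t))I_0\zeta\|\to0\qquad(t\to+\infty).$$
Thus, for every test vector $\Psi$, the spectral measure of $L_0$ in $(\alpha_x^\pm(f)I_0)^*\Psi$ has a Fourier transform that vanishes at infinity. The vectors with this property form a closed subspace on which $e^{-itL_0}\to0$ weakly. By Lemma 5.3, its orthogonal complement is $\mathbb C\Omega$.

For $\Psi=\tilde A\Omega^\infty$, let $\Psi_k$ be the fiber transform of the rapidly decaying vector $\tilde A^*\Psi$. Formula (4.3) follows by commuting $\tilde A$ with $U_{-t}SU_t$ and using $S\Omega^\infty=I_kS\Omega$. ∎

### 5.4 A coercivity estimate

**Lemma 5.4.** *For $k\in\mathbb T^d$, $a\in\mathbb C$, and $\zeta\in\mathscr K$ in the domain of $N^{1/2}$ with $\zeta\perp\Omega$,*
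$$\|YI_k(\zeta+a\Omega)\|\ge c\,(\|\zeta\|+|k||a|).$$

*Proof.* We first show that a bounded sequence $\zeta_n$ with $YI_{k_n}\zeta_n\to0$ is precompact. By (5.3), $\|N^{1/2}\zeta_n\|$ is bounded. Also, $\alpha_x^\pm(f)I_{k_n}\zeta_n\to0$ for all $x$ and $f$.

Fix $z$ with $\varepsilon_z\ne0$, and fix $\epsilon>0$. We have $\|[1_z^\#(u'),1_0^\#(u)]I_k\|\le2$. As $u,u'\to0$, this operator divided by $u-u'$ tends to a non-zero multiple of $E_{0z}^\#I_k$, uniformly on our sequence. By Lemma 5.2 and the Hahn–Banach theorem, products of admissible functions span a dense subspace of $L^1(\{u'<u\})$. Hence some linear combination $A$ of the operators (5.5) satisfies
$$\sup_n\|(\tilde A-E_{0z}^r)I_{k_n}\zeta_n\|\le\epsilon.$$
By (5.6), $(N+1)^{-1/2}(A-\tilde A)I_{k_n}\zeta_n\to0$. By Lemma 5.1(1), $\sup_k\|1(|X^l|>R)AI_k\|\to0$ as $R\to\infty$. For large $R$, we conclude that
$$\limsup_n\|1(|X^l|>R)(N+1)^{-1/2}\zeta_n\|\le C\epsilon.$$
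Thus the distance between the two particles is tight.

Now use $bI_{k_n}\zeta_n\to0$ in (5.3). It shows that $\alpha_0I_{k_n}\zeta_n$ is tight both in the position of the right particle and in the factor $\mathfrak h$. Equivalently, the expected number of bosons of $\zeta_n$ outside a suitable finite-dimensional one-boson space is arbitrarily small. Together with the bound on $N$, this proves precompactness.

Suppose now that the lemma fails along a sequence with $\|\zeta_n\|+|k_n||a_n|=1$. Pass to a subsequence such that $k_n\to k$, $\zeta_n\rightharpoonup\zeta$, and $a_n(e^{i(k_n,y)}-1)\to u(y)$. The function $u$ is linear if $k=0$, and is a multiple of $e^{i(k,y)}-1$ otherwise. By (5.4),
$$YI_{k_n}\zeta_n\to-\sum_yu(y)Y\Omega_y.$$
The operator $YI_k(N+1)^{-1/2}$ and its adjoint are strongly continuous in $k$. Hence the limit equals $YI_k\zeta$, and $YI_{k_n}(\zeta_n-\zeta)\to0$. By the first part, $\zeta_n\to\zeta$ in norm.

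The tempered vector $I_k\zeta+\sum_yu(y)\Omega_y$ is annihilated by $Y$. Modulo $\Omega^\infty$, it is an eigenvector of translations, so it is annihilated by all $\alpha_x^\pm(f)$. Lemma 5.3 and $\zeta\perp\Omega$ force $u=0$ and $\zeta=0$. This contradicts the normalization. ∎

## 6 Proof of Theorem 4.3

### 6.1 Truncation and splitting of the reservoirs

Let $T$ be large and put $R=\log^2T$. A quantity is *negligible* if it is $O(e^{-cR})$. It remains negligible after multiplication by any fixed power of $T$.

In Sections 6 and 7, we replace $g^l,g^r$ by their restrictions to $|\tau|\le R-1$. The symbols $U_t,L_k,\alpha^\pm,b,\Delta$ now refer to this truncated model, while $\Omega$ and $Y$ keep their original meaning. By Duhamel's formula, truncation changes $U_t(N+1)^{-1/2}$ by at most $C(1+t^2)e^{-cR}$. Lemma 5.1 and (5.1)–(5.3) remain valid with uniform constants. The KMS relation is not needed for the truncated model.

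Fix a large constant $p$, to be chosen below, and set
$$n=R^p,\qquad\nu=nR,\qquad\eta=\Lambda^{-\delta/2}=R^{-2p}.$$
Split $w=w_1+w_2+w_3$, where
$$w_1=1,\qquad w_2=\min(w,\Lambda)-1\ge1,\qquad w_3=(w-\Lambda)_+.$$
Let $\mathfrak h_1,\mathfrak h_2,\mathfrak h_3$ be the corresponding spaces. The map $v\mapsto(v,v,v)$ embeds $\mathfrak h$ isometrically in their direct sum. We obtain an enlarged Fock space with three types of bosons, and call the original vectors *physical*. They form an invariant subspace, on which $\alpha_x(\tau)$ coincides with the ordinary annihilation operator of type 1.

Lemma 5.4 holds in the enlarged space, because the additional modes are decoupled and add their number operator to $(YI_k)^*YI_k$. By (2.2) and the proof of (2.5), restrictions of $g^\sigma$ to intervals have $\mathfrak h_3$-norm at most $C\eta$. In $d=1$, there are no bosons of type 3.

Let $V\subset\mathfrak h_1\oplus\mathfrak h_2$ consist of the pairs supported in $[-3R,3R]$, and let $P_V$ be the orthogonal projection onto $V$. Let $\Pi$ project onto the states whose bosons all lie in $V\oplus\mathfrak h_3$. The operator
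$$Y'=\big(P_Vb,\ 1_{|\tau|\le R}\,e^{-|\tau|}\Delta_0(\tau)\big)$$
commutes with $\Pi$, since it involves $1_0^\#(u)$ only for $|u|\le2R$.

Finally, let $[\zeta]$ be the norm of the component of $\zeta$ with at most $R$ bosons, all of type 1 and with ages in $[-R,R]$. For a physical vector, this is the unweighted $L^2$-norm of the corresponding restriction of its wave function.

### 6.2 An estimate by counting bosons

**Lemma 6.1.** *For physical $\zeta\in\mathscr K$,*
$$\int_0^T\|\chi_\nu Y'U_tI_k\zeta\|^2dt\le C\Lambda^2R^2\nu\|\zeta\|^2.$$

*Proof.* Let $\chi_\nu^\tau$ project onto the states with at most $\nu$ bosons of type 1 older than $\tau$. In any configuration, at most $\nu+1$ bosons of type 1 have at most $\nu$ older ones. Therefore, for any value of $\nu$,
$$\int\|\chi_\nu^\tau\alpha_0(\tau)I_k\zeta\|^2d\tau\le(\nu+1)\|\zeta\|^2.\tag{6.1}$$
Bosons of type 1 older than $R-1$ move freely. Thus, for $\tau\ge R-1$ and $u\ge0$,
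$$U_u\alpha_x(\tau)=\alpha_x(\tau+u)U_u,\qquad U_u\chi_\nu^\tau=\chi_\nu^{\tau+u}U_u.\tag{6.2}$$
Put $h(\tau)=\chi_\nu^\tau\alpha_0(\tau)U_TI_k\zeta$. Since $\chi_\nu=\chi_\nu\chi_\nu^\tau$, for $\tau\ge R$ and $0\le t\le T$ we have
$$\chi_\nu\alpha_0(\tau)U_tI_k\zeta=\chi_\nu U_{t-T}h(\tau+T-t),\qquad\|h\|_2^2\le(\nu+1)\|\zeta\|^2.\tag{6.3}$$
There is a symmetric formula for $\tau\le-R$.

For $|\tau|\le R$, use $\alpha_0^\pm(\tau)=U_{\mp2R}\alpha_0(\tau\pm2R)U_{\pm2R}$. By Lemma 5.1(2), $\chi_\nu U_{\mp2R}(1-\chi_{3\nu})(N+1)^{1/2}$ is negligible. Formula (6.3), with $3\nu$ in place of $\nu$, then gives
$$\int_0^Tdt\int_{-R}^Rd\tau\,\|\chi_\nu\alpha_0^\pm(\tau)U_tI_k\zeta\|^2\le CR\nu\|\zeta\|^2.\tag{6.4}$$
Since $w_1,w_2\ge1$, duality gives
$$\|P_Vv\|\le\sum_{a=1,2}\|1_{[-3R,3R]}w_av\|_2,$$
where $w_a$ acts as a Fourier multiplier of norm at most $\Lambda$. So (6.4) controls $\Delta_0$ and the part of $b$ with $|\tau|\le R$.

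By (6.3), the part with $\tau>R$ is controlled by the inequality
$$\int_R^{R+T}\big\|1_{[u-4R,u+2R]}\,w_a1_{(u,\infty)}h\big\|_2^2\,du\le C\Lambda^2R\log^2T\,\|h\|_2^2.$$
To prove it, use the Rademacher–Menshov decomposition. Write $(u,\infty)$ as the union of an interval of length at most one, $O(\log T)$ dyadic intervals, and a fixed half-line. The first piece contributes at most $\Lambda^2\|h\|_2^2$. Each fixed interval or half-line $I$ contributes at most $6R\Lambda^2\|1_Ih\|_2^2$. Apply Cauchy–Schwarz and sum over the $O(\log T)$ dyadic scales. The part with $\tau<-R$ is symmetric. ∎

### 6.3 Coercivity without the third reservoir

Lemma 6.1 gives no control of the bosons of type 3. We control them through the motion of the particle, by a Hardy inequality.

**Lemma 6.2.** *If $p$ is large enough, there is a linear functional $\ell$ on $\mathscr K$, of norm at most 2, such that*
$$[\zeta-\ell(\zeta)\Omega]+|k||\ell(\zeta)|\le C\|\chi_\nu Y'I_k\zeta\|+CT^{-1/2}\|\zeta\|.$$

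*Proof.* Let $\|\zeta\|=1$. In this proof, the exponents in factors $R^C$ do not depend on $p$. We write $o(1)$ for quantities bounded by $R^{C-p/2}$, and choose $p$ so that they tend to zero.

*Step 1: dressing.* Let $\mathscr F_3$ be the Fock space of type 3, and let $F_\gamma'$ be the restriction of $F_\gamma$ to $|\tau|\le R-1$. For $f\in\mathscr F_3$, define
$$\mathcal J_yf=\mathcal N\int_{\gamma_{\beta/2}=y}d\mu(\gamma)\,e^{S_\gamma+\|F_\gamma\|^2/2}\,|\gamma_0,y\rangle\otimes\mathcal W(F_\gamma')f.$$
Then $\Pi\mathcal J_y=\mathcal J_y$, and $\mathcal J_y\mathrm{vac}-\Omega_y$ is negligible.

The operator $P_V\alpha_0$ acts on $\mathcal W(F_\gamma')f$ by tensoring with the $V$-component of $F_\gamma'$ at the origin. Thus $Y'\mathcal J_y$ is an integral of operators $\mathcal W(F_\gamma')$ and $1_0^\#(u)\mathcal W(F_\gamma')$, $|u|\le2R$, with vector coefficients of bounded total mass. Its norm is at most $e^{CR-c|y|}$.

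Put $\Theta=e^{-\min(N,\nu)/n}$. Let $\iota$ be the isometry that moves all bosons of type 3 into an auxiliary copy of $\mathscr F_3$. For $O=\mathcal W(F_\gamma')$ or $O=1_0^\#(u)$, Duhamel's formula gives
$$\|\Theta O\Theta^{-1}-O\|\le R^C\sqrt\nu/n,\qquad\|(\iota O-(O\otimes1)\iota)(N+1)^{-1/2}\|\le R^C\eta.\tag{6.5}$$
For the first bound, note that $\|\Theta\Phi(F)\Theta^{-1}-\Phi(F)\|\le C\|F\|\sqrt\nu/n$. For the second, compare both terms with the model in which type 3 is uncoupled. The bounds for $1_0^\#(u)$ also hold after composition with $I_k$, as do the same bounds for $P_V\alpha_0$.

*Step 2: decomposition.* Put $\zeta^\flat=\chi_\nu\Pi\zeta$. Since $\Theta=e^{-R}$ for $N\ge\nu$, we have, up to a negligible error,
$$\|\Theta Y'I_k\zeta^\flat\|\le\|\chi_\nu Y'I_k\zeta\|.\tag{6.6}$$
Write $\langle\Omega|\cdot\rangle$ for the partial scalar product in the first tensor factor. By (6.5), the operator $f\mapsto\chi_\nu\langle\Omega|\iota\mathcal J_0f\rangle$ equals $1+o(1)$ on $\chi_\nu\mathscr F_3$. Inverting it, we obtain
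$$\zeta^\flat=\mathcal J_0f+\zeta',\qquad f=\chi_\nu f,\qquad\|f\|\le2,\qquad\chi_\nu\langle\Omega|\iota\zeta'\rangle=0.$$
Let $\kappa$ be the $\mathbb T^d$-valued momentum operator on $\mathscr F_3$ defined by $e^{i(\kappa,y)}=e^{i(k,y)}\mathcal T_y$. We shall estimate
$$\mathcal E=\|\Theta\zeta'\|+\big\||\kappa|\Theta f\big\|+T^{-1/2}.$$
Adding $m$ bosons changes $\Theta$ by a factor between $e^{-m/n}$ and 1, and $\|(e^{N/n}-1)\Omega\|\le C/n$. Hence
$$\|\langle\Omega|\iota\Theta\zeta'\rangle\|\le o(1)\mathcal E.\tag{6.7}$$
Since $\|e^N\mathcal W(F_\gamma')e^{-2N}\|\le C$, the part of $N^{1/2}\zeta'$ with $N>3\nu$ is negligible. Thus $\|N^{1/2}\Theta\zeta'\|\le C\sqrt\nu\,\mathcal E$.

*Step 3: a Hardy inequality.* If $d\ge2$, then for every $x$ and $v\in\mathfrak h_3$,
$$\|a(e_x\otimes v)\Theta f\|\le C\|v\|\sqrt{\nu\log T}\;\mathcal E.\tag{6.8}$$
Indeed, take Fourier transforms in the boson positions. Apply Cauchy–Schwarz in the momentum of the annihilated boson with weight $T^{-1}+|\kappa|^2$, and use $\int_{\mathbb T^d}(T^{-1}+|q|^2)^{-1}dq\le C\log T$. For $d=1$ there is nothing to estimate.

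Let $Z$ be either $\mathcal J_0$ or $Z_*=\sum_{|y|\le R^2}Y'\mathcal J_y$. Wick-order it with respect to type 3:
$$Z=\sum_{m,m'\ge0}\frac1{m!\,m'!}\int dz_{mm'}\otimes a^*(h_1)\cdots a^*(h_m)\,a(h_{m+1})\cdots a(h_{m+m'}).\tag{6.9}$$
The vector-valued coefficients are vacuum expectations of multiple commutators with annihilation and creation operators. Each commutator either produces a factor $F_\gamma'$ or inserts an interaction $\sum_x1_x^\#e_x\otimes g^\#$ into a propagator. Consequently, every $h$ in (6.9) has the form $e_x\otimes v$ with $\|v\|_{\mathfrak h_3}\le C\eta$.

Each insertion time ranges over an interval of length $O(R)$. The sums over sites are controlled by Lemma 5.1(1), which gives
$$\sup_{x,y}\sum_{x',y'}\|1_{x'}^l1_{y'}^rU_u1_x^l1_y^r\|\le CR^{2d},\qquad|u|\le2R.$$
Therefore $\int\|dz_{mm'}\|\le R^{C(m+m'+1)}$.

Let $Z^{\rm cr}$ be the part of (6.9) with $m'=0$. In every other term, apply (6.8) to one annihilation operator and bound each remaining operator by $C\eta\sqrt{\nu+m}$. Moving $\Theta$ to the right costs at most $e^{m'}$. Summing gives
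$$\|\Theta(Z-Z^{\rm cr})f\|\le o(1)\mathcal E.\tag{6.10}$$

The operator $Z^{\rm cr}$ is determined by $Z\,\mathrm{vac}$. By (5.4), $Z_*\mathrm{vac}$ is negligible. Its component with $m$ bosons of type 3 also has norm at most $R^C(\eta R^C)^m$. Hence
$$\|Z_*^{\rm cr}f\|\le C\sum_m(\nu+1)^{m/2}\min\big(e^{-cR},R^C(\eta R^C)^m\big).$$
Bounding the minimum by the geometric mean shows that this is negligible. We conclude that $\|\Theta Z_*f\|\le o(1)\mathcal E$.

*Step 4: conclusion.* Up to a negligible error,
$$Y'I_k\zeta^\flat=Y'I_k\zeta'+Z_*f+\sum_{|y|\le R^2}Y'\mathcal J_y(e^{i(\kappa,y)}-1)f.$$
Apply $\iota\Theta$. The middle term was estimated in Step 3. In the other terms, move $\Theta$ and $\iota$ to the right using (6.5). The error is $o(1)\mathcal E$, by Step 2 and the bound $\|\Theta(e^{i(\kappa,y)}-1)f\|\le|y|\mathcal E$.

We may then replace $Y'$ by $Y$ at the same cost. Indeed, the first factor of $\iota\zeta'$ contains only bosons in $V$, and all components of type 3 in (5.3) and in $F_\gamma$ are $O(\eta)$. Using (5.4), we obtain
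$$\iota\Theta Y'I_k\zeta^\flat=(Y\otimes1)\sum_y\big(\mathcal T_y\otimes e^{i(\kappa,y)}\big)\big(\iota\Theta\zeta'+\Omega\otimes\Theta f\big)+o(1)\mathcal E.$$
Diagonalize $\kappa$ and apply Lemma 5.4 at each of its values. With (6.6) and (6.7), this yields
$$\mathcal E\le C\|\chi_\nu Y'I_k\zeta\|+CT^{-1/2}.$$
Set $\ell(\zeta)=\langle\mathrm{vac},f\rangle$. Then $|k||\ell(\zeta)|\le\mathcal E$ and $[\zeta']\le C\mathcal E$. By (6.10) with $Z=\mathcal J_0$, also $[\mathcal J_0f-\ell(\zeta)\Omega]\le C\mathcal E$. Since $[\zeta-\zeta^\flat]=0$, the lemma follows. ∎

With $p$ now fixed, Lemmas 6.1 and 6.2 give, for physical $\zeta$ and $\zeta_t=e^{-itL_k}\zeta$,
$$\int_0^T\Big([\zeta_t-\ell(\zeta_t)\Omega]^2+|k|^2[\zeta_t]^2\Big)dt\le R^C\|\zeta\|^2.\tag{6.11}$$
Take $\zeta=\Omega$. We have $[\Omega]\ge c$ for large $T$, and $[\,\cdot\,]\le\|\cdot\|$. If $|k|^2T$ exceeds a sufficiently large power of $\log T$, the time average of $[\zeta_t]^2$ tends to zero. The truncation error is negligible, so Theorem 4.3 follows. ∎

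## 7 Proof of Theorem 4.4

Put $\mathcal M=\|\theta\|+\|\theta'\|+K\sqrt T$ and $m=\lceil\sqrt{\log T}\rceil$. Note that $R^{Cm}$ grows more slowly than any positive power of $T$.

We replace the dynamics by the truncated dynamics and the sources by $j_R,j_R'$. This changes $\theta$ and $\theta'$ by negligible multiples of $K$. For $u\ge0$,
$$\theta=e^{-u/T}e^{-iuL_k}\theta+\int_0^ue^{-t/T}e^{-itL_k}j_R\,dt.\tag{7.1}$$
Bosons are created with ages in $[1-R,R-1]$ and then grow older. Thus all ages in $\theta$ exceed $-R$, and all ages in the integral are at most $R-1+u$.

Set $\theta^\circ=\theta-\ell(\theta)\Omega$. Since $\langle\theta',\Omega\rangle$ is a negligible multiple of $K$, it suffices to estimate $\langle\theta',\theta^\circ\rangle$.

### 7.1 Many bosons

We have $M_+(-R)\theta=0$. Use (7.1) with $u=R$ and Lemma 5.1(3), and argue symmetrically for $\theta'$. This gives
$$\|e^{M_+}\theta\|+\|e^{M_-}\theta'\|\le C\mathcal M.\tag{7.2}$$
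The same bound holds for $e^{M_+}\theta^\circ$. By Lemma 5.1(4),
$$|\langle\theta',(1-\chi_m)\theta^\circ\rangle|\le C\vartheta^m\mathcal M^2.\tag{7.3}$$

### 7.2 Few bosons

It remains to prove
$$\|\chi_m\theta^\circ\|\le CT^{-c}\mathcal M.\tag{7.4}$$

By (6.2) and (7.1), for $a\ge1$, $u\ge0$ and $\tau_1,\dots,\tau_a>R-1$,
$$\prod_{i=1}^a\alpha_{x_i}(\tau_i+u)\,I_k\theta=e^{-u/T}U_u\prod_{i=1}^a\alpha_{x_i}(\tau_i)\,I_k\theta.\tag{7.5}$$
Let $\varrho=\min(|X^l|,|X^r|)$. We can choose $\tau_0\in(R-1,R)$ such that $\zeta=\alpha_0(\tau_0)I_k\theta\in\mathscr H$ satisfies
$$\|\chi_{2R^2}\zeta\|\le CRT^{-1/2}\mathcal M,\qquad\|(N+1)^{-1/2}e^{M_+}\zeta\|\le C\mathcal M,\qquad\|e^{c\varrho}\zeta\|\le e^{CR}\mathcal M.\tag{7.6}$$
For the first bound, insert (7.5) and (6.2) into (6.1), with $2R^2$ in place of $\nu$, and integrate $e^{-2u/T}$.

The other two bounds hold in mean square over $\tau_0$, which suffices. The second follows from (7.2). For the third, (5.1) gives
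$$\zeta=\int_0^{2R}e^{-u/T}\Big(U_u\alpha_0(\tau_0-u)I_kj_R-iG_0(\tau_0;u)U_uI_k\theta\Big)du.$$
Each term is $U_u$ applied to a vector supported in $\{\varrho\le R\}$, so Lemma 5.1(1) applies.

Call a boson *old* if its age exceeds $\tau_0$. For each $m'\le m$, decompose the $m'$-boson wave function according to which bosons are old and which of these is the youngest. There are at most $m2^m+1$ pieces. The part of $\Omega$ with an age outside $[-R,\tau_0]$ is negligible.

*The piece with no old bosons.* We have $\|L_k\theta\|\le2K$, so $\|e^{-itL_k}\theta-\theta\|\le2Kt$. Averaging over $0\le t\le T^{1/4}$ and using (6.11), we obtain
$$[\theta^\circ]\le R^CT^{-1/8}\|\theta\|+CT^{1/4}K\le R^CT^{-1/8}\mathcal M.$$
Apply (2.4) in each age variable. This piece of $\theta^\circ$ has norm at most $R^{Cm}T^{-1/8}\mathcal M$.

*A piece with $a\ge1$ old bosons.* Label the youngest old boson by 1. By translation invariance, we may compute the norm with $x_1=0$ fixed in place of the right particle. Define
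$$\zeta^{(a)}=\Big(\prod_{i=2}^a1(\tau_i>\tau_0)\,\alpha_{x_i}(\tau_i)\Big)\zeta\ \in\ (\ell^2\otimes\mathfrak h)^{\otimes(a-1)}\otimes\mathscr H.$$
Each age cutoff costs only a constant, by (2.3).

Fix $\tau_1=\tau_0+u$. By (7.5), the piece is a constant of modulus at most one times a restriction of the wave function of $e^{-u/T}U_u\zeta^{(a)}$, with the other old ages translated by $u$. Apply (2.4) to the ages that are not old. The norm in all variables except $\tau_1$ is then at most
$$R^{Cm}e^{-u/T}\,[U_u\zeta^{(a)}].\tag{7.7}$$
We claim that, for every interval $I\subset\mathbb R_+$ of length $T$,
$$\int_I[U_u\zeta^{(a)}]^2du\le R^{Cm}\,\frac{\mathcal G(T)}T\,\mathcal M^2,\qquad\mathcal G(T)=\int_{\mathbb T^d}\min(T,|q|^{-2})\,dq.\tag{7.8}$$

First consider the part of $\zeta^{(a)}$ with $N>R^2$. By Lemma 5.1(3) and (4), uniformly in $u\ge0$,
$$[U_u(1-\chi_{R^2})\zeta^{(a)}]\le Ce^{2R}\|e^{-M_-}(1-\chi_{R^2})\zeta^{(a)}\|\le Ce^{2R}\|\vartheta^N(1-\chi_{R^2})e^{M_+}\zeta^{(a)}\|.$$
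Annihilation does not increase $M_+$. By the second bound in (7.6), the last expression is at most $Ce^{2R}\sup_{N>R^2}\vartheta^N(CN)^m\mathcal M$. This is a negligible multiple of $\mathcal M$.

Next let $\Psi=\chi_{R^2}\zeta^{(a)}$. If either particle is confined to one site, the fiber transform of a vector has the same norm as the vector, at every momentum. Split $\Psi$ according to which particle is closer to the origin, and then according to its position. Cauchy–Schwarz and the first and third bounds in (7.6) give
$$\sup_q\|\hat\Psi(q)\|\le C\|(1+\varrho)^d\Psi\|\le R^{Cm}T^{-1/2}\mathcal M,$$
since the region $\varrho>R^2$ contributes negligibly. In each fiber $q$, use the better of (6.11) and the trivial bound. Integration over $q$ proves (7.8).

Finally, divide the range of $\tau_1$ into intervals of length $T$ and apply (2.4) on each. The exponential factor in (7.7) makes the sum converge. The squared norm of our piece is therefore at most
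$$R^{Cm}\,T^{-\delta}\,\mathcal G(T)\,\mathcal M^2.$$
For $d\ge2$, we have $\mathcal G(T)\le C\log T$ and $\delta>0$. For $d=1$, we have $\mathcal G(T)\le C\sqrt T$ and $\delta=1$. In both cases, summing the pieces proves (7.4). Together with (7.3), this proves Theorem 4.4. ∎

## APPENDIX A

We give three classes of reservoirs that satisfy Assumption 2.2.

**Analytic densities.** In Appendix A of [8], the decay assumption is formulated as membership of $\psi$ in the Hardy space $H^1$ of a strip. Put $\psi_s(\xi)=\psi(\xi)+\psi(-\xi)$. Its non-real zeros occur in conjugate pairs, and its real zeros have even order. Let $B$ be the Blaschke product of the strip containing half of each real zero and one zero from each pair. Put $B^\sharp(z)=\overline{B(\bar z)}$. Then
$$\varphi=B\,\big(\psi_s/(BB^\sharp)\big)^{1/2}(1+e^{\beta\xi})^{-1/2}$$
satisfies condition 1 in a narrower strip, and $\psi=|\varphi|^2$. These reservoirs correspond to constant $w$.

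**Measurable form factors.** Take such a density $\psi_0$, and multiply the form factor by any measurable function of the frequency whose modulus is bounded above and away from zero. Assumption 2.2 then holds in every dimension. For example, take
$$\psi(\xi)=\Big(2+\sum_{n\ge1}2^{-n}\cos(t_n\xi)\Big)\psi_0(\xi).$$
If $t_n$ increases sufficiently fast, then $|\hat\psi(t_n)|\ge c2^{-n}$. Given any positive function $r(t)\to0$, we can therefore arrange that $\limsup_{t\to\infty}|\hat\psi(t)|/r(t)=\infty$.

**Ohmic and sub-Ohmic baths.** For $0<a\le1$ and $\xi_c>0$, consider
$$\psi(\xi)=\frac{|\xi|^ae^{-|\xi|/\xi_c}}{|e^{\beta\xi}-1|},\qquad\varphi(\xi)=\frac{(1+\xi^2)^{a/4}}{\big((1+e^{\beta\xi})\cosh(\xi/\xi_c)\big)^{1/2}}.$$
Then $w=\psi/|\varphi|^2$ is comparable to $1+|\xi|^{a-1}$, which satisfies condition 2. The Ohmic case $a=1$ is covered in every dimension. For $d\ge2$, all $0<a<1$ are covered, and $\hat\psi(t)\sim c|t|^{-a}$. Finitely many integrable power singularities at non-zero frequencies can be included in the same way.

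## References

[1] H. Araki, E. J. Woods. Representations of the canonical commutation relations describing a nonrelativistic infinite free Bose gas. *J. Math. Phys.* 4 (1963).

[2] V. Bach, J. Fröhlich, I. M. Sigal. Renormalization group analysis of spectral problems in quantum field theory. *Adv. Math.* 137 (1998).

[3] I. Benjamini, G. Kalai, O. Schramm. Noise sensitivity of Boolean functions and applications to percolation. *Publ. Math. IHÉS* 90 (1999).

[4] R. Coifman, C. Fefferman. Weighted norm inequalities for maximal functions and singular integrals. *Studia Math.* 51 (1974).

[5] J. Dereziński, V. Jakšić. Spectral theory of Pauli–Fierz operators. *J. Funct. Anal.* 180 (2001).

[6] J. Dereziński, V. Jakšić, C.-A. Pillet. Perturbation theory of $W^*$-dynamics, Liouvilleans and KMS-states. *Rev. Math. Phys.* 15 (2003).

[7] W. De Roeck, J. Fröhlich. Diffusion of a massive quantum particle coupled to a quasi-free thermal medium. arXiv:0906.5178.

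[8] W. De Roeck, J. Fröhlich, A. Pizzo. Quantum Brownian motion in a simple model system. arXiv:0810.4537.

[9] W. De Roeck, J. Fröhlich, K. Schnelli. Quantum diffusion with drift and the Einstein relation I, II. arXiv:1306.4366, arXiv:1306.4367.

[10] W. De Roeck, A. Kupiainen. 'Return to equilibrium' for weakly coupled quantum systems: a simple polymer expansion. arXiv:1005.1080.

[11] W. De Roeck, A. Kupiainen. Diffusion for a quantum particle coupled to phonons in $d\ge3$. arXiv:1107.4832.

[12] H. Helson, G. Szegő. A problem in prediction theory. *Ann. Mat. Pura Appl.* 51 (1960).

[13] R. Hunt, B. Muckenhoupt, R. Wheeden. Weighted norm inequalities for the conjugate function and Hilbert transform. *Trans. Amer. Math. Soc.* 176 (1973).

[14] V. Jakšić, C.-A. Pillet. On a model for quantum friction III. Ergodic properties of the spin-boson system. *Commun. Math. Phys.* 178 (1996).

[15] Y. Kang, J. Schenker. Diffusion of wave packets in a Markov random potential. *J. Stat. Phys.* 134 (2009).

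[16] T. Kato. Wave operators and similarity for some non-selfadjoint operators. *Math. Ann.* 162 (1966).

[17] M. Könenberg, M. Merkli, H. Song. Ergodicity of the spin-boson model for arbitrary coupling strength. arXiv:1403.3634.

[18] M. Maxwell, M. Woodroofe. Central limit theorems for additive functionals of Markov chains. *Ann. Probab.* 28 (2000).
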